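# Supersolid Ground States of the Two-Dimensional Extended Bose-Hubbard Model Arbitrarily Close to Half-Filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the soft-core Bose-Hubbard model with nearest-neighbor repulsion on the square lattice has supersolid ground states at low filling. Earlier evidence, including the phase diagrams of T. Ohgoe, T. Suzuki, and N. Kawashima [arXiv:1206.3670], comes from finite-size simulations and approximate theories. Our result holds at zero temperature in the thermodynamic limit. Fix an integer $k\ge1$. If $4V$ is slightly larger than $U$ and the hopping is small, checkerboard long-range order and Bose-Einstein condensation coexist at fillings just above $k/2$. The filling can be arbitrarily close to $1/2$, the hopping can be arbitrarily small, and the condensate density is at least a fixed multiple of the doping.

## I. INTRODUCTION

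A supersolid is a crystal that also carries a Bose-Einstein condensate. Andreev and Lifshitz [1] and Chester [2] proposed that it arises when mobile defects condense while the crystal survives. On a lattice, this scenario competes with phase separation, which prevails for hard-core bosons with nearest-neighbor repulsion on the square lattice [3].

For soft-core bosons, Sengupta *et al.* [4] gave a strong-coupling argument and quantum Monte Carlo evidence for a supersolid above half-filling. Gutzwiller calculations [5] predicted larger supersolid regions. Ohgoe, Suzuki, and Kawashima [6] then mapped the phase diagram numerically up to the third insulating lobe. They found supersolids next to each checkerboard lobe, reaching half-filling and below for large hopping.

To our knowledge, none of these low-filling supersolids has been proved to exist. Convergent expansions describe gapped solids [7]. Reflection positivity gives condensation for half-filled hard-core bosons [8], but needs a particle-hole symmetry that is absent here. Condensation was recently proved for the dilute hard-sphere gas in three dimensions [9]. That proof resamples trajectories in a frozen bath along random routes through space, with detours around bad cells. Such averaging over routes goes back to Refs. [10–12].

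In this paper, we prove the Andreev-Lifshitz-Chester scenario for the Hamiltonian of Ref. [6] in two dimensions. We also use a frozen bath, random routes, and detours, but two further steps are needed. First, routes in a plane overlap too often, so ours run through space-time. They act by reconnecting pieces of world lines of different durations. Second, the crystal is spontaneously formed and must be controlled without a spectral gap.

Section II introduces the model and its world lines, and Sec. III states the result. Section IV proves checkerboard order. Section V describes the world lines in a space-time block, and Sec. VI proves condensation. Section VII is a summary.

## II. MODEL AND METHOD

On the $L\times L$ torus with $L$ even and sublattices $A,B$, let

$$H=-t\sum_{\langle ij\rangle}(b_i^\dagger b_j+\mathrm{h.c.})-\mu\sum_in_i+\frac U2\sum_in_i(n_i-1)+V\sum_{\langle ij\rangle}n_in_j,\tag{1}$$

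with $t,U,V>0$. Its lowest eigenvalue on Fock space is $E_0$. The density, structure factor, and condensate density are

$$\rho=\frac{\sum_i\langle n_i\rangle}{L^2},\quad S(\pi,\pi)=\frac{\langle(\sum_An_i-\sum_Bn_i)^2\rangle}{L^4},\quad\rho_0=\frac{\sum_{i,j}\langle b_i^\dagger b_j\rangle}{L^4}.$$

These observables conserve particle number, so it suffices to treat a ground state $\psi$ of definite particle number. By the Perron-Frobenius theorem, $\psi$ is nonnegative and translation invariant.

Fix an integer $k\ge1$, assume $4V>U$, and define $D,\lambda,\varepsilon$ by

$$D=k(4V-U),\quad\lambda=\tfrac12\Big(\sqrt{D^2+64(k+1)t^2}-D\Big),\quad\mu=kU-(1-\varepsilon)\lambda.\tag{2}$$

We use units in which $\lambda=1$, so that $16(k+1)t^2=D+1$. For a bond $e=\langle ij\rangle$, put $n_e=n_i+n_j$. Up to a constant, the diagonal part of $H$ is $\sum_eh_e+(1-\varepsilon)\sum_in_i$, where

$$h_e=\frac U8(n_e-k)(n_e-k-1)+\frac D{4k}n_in_j.$$

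A bond is *perfect* if $h_e=0$, that is, if one end is empty and the other holds $k$ or $k+1$ bosons. For $U\ge D$, every imperfect bond satisfies

$$h_e\ge cD(1+n_e^2).\tag{3}$$

A box is *clean* if its occupations are $k1_A+1_X$, where $X$ contains no two neighbors. The points of $X$ are the *interstitials*. Exchanging $A$ and $B$ gives a second *orientation*. All definitions apply to both orientations and are written for the first.

Expanding $\langle\psi|e^{-2\beta(H-E_0)}|\psi\rangle=1$ in the hopping gives a probability measure $\mathbb P$ on trajectories over $[-\beta,\beta]$. We take $\beta$ larger than all times used below. Let $a_x$ lower $n_x$ by one with matrix element 1. Inserting operators $a_x$ and $a_x^\dagger$ gives positive weights to trajectories with *open ends*.

In a clean box, interstitials follow well-defined world lines. They hop with amplitude $\sqrt{D+1}/4$, and their energy is $1-\varepsilon$ on $A$ and $D+1-\varepsilon$ on $B$. Let $P_x$ be the law of the walk that jumps to a uniformly chosen neighbor at rate 1 on $A$ and rate $D+1$ on $B$. It is reversible for the measure $m$ equal to 1 on $A$ and $1/(D+1)$ on $B$.

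Two paths *meet* if they occupy equal or neighboring sites at some time. In the interior of a clean box, adding a path $\gamma$ on $[s,s']$ that meets no other interstitial multiplies the weight by exactly

$$\Omega(d\gamma)=e^{\varepsilon(s'-s)}\,[m(\gamma_s)/m(\gamma_{s'})]^{1/2}\,P_{\gamma_s}(d\gamma).\tag{4}$$

Finally, let $W(\tau)$ be piecewise constant, symmetric, and entrywise nonnegative, with $W(\tau)\le H-E_0+q(\tau)$. Then

$$\langle\psi|\mathcal T e^{-\int(H-E_0-W)d\tau}|\psi\rangle\le e^{\int q\,d\tau}.\tag{5}$$

Every term in the expansion of the left side is nonnegative. Thus (5) turns operator inequalities into probability bounds.

## III. SUPERSOLID REGION IN THE GRAND-CANONICAL ENSEMBLE

**Theorem.** *For every $k\ge1$ there are $c,C,\varepsilon_0>0$ with the following property. For each $\varepsilon_1\in(0,\varepsilon_0)$ there is $\delta>0$ such that, if*

$$0<4V-U\le\delta U,\qquad0<t\le\delta(4V-U),\qquad\varepsilon_1\le\varepsilon\le\varepsilon_0,$$

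*then for all sufficiently large even $L$, every ground state of (1) satisfies*

$$c\,\varepsilon|\ln\varepsilon|\le\rho-k/2\le C\varepsilon|\ln\varepsilon|,\tag{6}$$

$$S(\pi,\pi)\ge k^2/5,\tag{7}$$

$$\rho_0\ge c\,(\rho-k/2).\tag{8}$$

This region has nonempty interior in $(t/U,V/U,\mu/U)$ and extends to arbitrarily small hopping. The cases $k=1,2,3$ lie above the three fillings studied in Ref. [6]. The logarithm in (6) is that of a dilute two-dimensional Bose gas [13].

We use the following conventions. Let $\ell$ be the power of 4 with $K_0\le\varepsilon\ell^2<16K_0$, where $K_0$ is a constant, and put

$$T=\ell^2,\qquad M=\ln\ell.$$

Here $T$ is a length of imaginary time, and $M/T$ is of order $\varepsilon|\ln\varepsilon|$. Constants are fixed in the order $\eta,n_0,c_0,K_0,R,\kappa,\theta,\kappa',p_0$. Then $\varepsilon_0$ is taken small, which makes $\ell$ large. We choose $\delta$ last, which makes $D$ and $U/D$ large.

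The symbol $\zeta$ denotes any quantity tending to zero with $\delta$ at fixed $\ell$, uniformly in $L$. Generic constants $c,C$ may depend on $k$ and on constants already fixed. Distances are in the maximum norm.

## IV. CHECKERBOARD ORDER

This section bounds the number of imperfect bonds and of interstitials by the excitation energy. Equation (7) and the upper bound in (6) follow.

### A. Energy of imperfect bonds

Put $\sigma_i=1$ if $i$ is an occupied $A$ site or an empty $B$ site, and $\sigma_i=-1$ otherwise. The two ends of a perfect bond have equal $\sigma$. The next proof uses Dobrushin's lattice shift [14].

**Lemma 1.** *For every set $S$ of bonds, $H-E_0\ge\frac12\sum_{e\in S}h_e-C|S|$.*

*Proof.* For a configuration $n$, let $\Gamma(n)$ consist of the imperfect bonds reachable from $S$ by steps of length at most 10 through imperfect bonds. If there are $L$ or more, add one row and one column of bonds to $S$, and define $\Gamma(n)$ from the enlarged set.

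Put two configurations in the same class if they have the same $\Gamma$ and the same occupations within distance 3 of $\Gamma$. It suffices to test the inequality on vectors $f\ge0$.

*Hops between classes.* A hop that changes the class of $n$ lies within distance 11 of $\Gamma(n)$ or of the possibly enlarged set $S$. There are at most $C(|S|+|\Gamma(n)|)$ such hops. Each such hop $n\leftrightarrow n'$ also lies within distance 3 of $\Gamma(n)$ or $\Gamma(n')$, since otherwise the classes coincide. Suppose it is near $\Gamma(n')$. Its amplitude is at most $tn_e$, and

$$2tn_ef(n)f(n')\le\alpha^{-1}f(n)^2+\alpha Dn_e^2f(n')^2.$$

Every bond near $\Gamma$ is perfect or belongs to $\Gamma$. By (3), with $\alpha$ small and then $D$ large, these hops lower the energy by at most $C|S|+\frac14\sum_\Gamma h_e$.

*One class.* The bonds with $\sigma_i\ne\sigma_j$ are dual to loops that together form a boundary mod 2. Each loop lies in $\Gamma$ or outside it. If $S$ was not enlarged, the loops in $\Gamma$ are contractible. If it was, those outside are contractible. In both cases there are signs $\varsigma_i$, fixed by the class, that change exactly across the loops in $\Gamma$.

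Define $\tilde n$ as follows. Within distance 2 of $\Gamma$, place the undoped crystal with orientation $\sigma_i\varsigma_i$. Elsewhere put $\tilde n_i=n_i$ if $\varsigma_i=1$, and $\tilde n_i=n_{i+(1,0)}$ if $\varsigma_i=-1$.

The shift reverses the orientation, and $\sigma\varsigma$ is constant along every bond near $\Gamma$. Hence every bond touching the replaced region is perfect. All other bonds of $\tilde n$ are copies of distinct bonds outside $\Gamma$. At most $C|\Gamma|$ bosons are added.

The map $n\mapsto\tilde n$ is injective on the class and preserves the amplitudes of hops within it. By the variational principle, the block of $H$ on this class is at least $E_0+\sum_\Gamma h_e-C|\Gamma|$. The lemma follows for large $D$. ∎

### B. Hops that damage the crystal

Consider a hop across $e$ and the bonds within distance 2 of $e$. Call the hop *tame* if these bonds are all perfect in one of the two configurations, and all have $n_{e'}\in\{k,k+1\}$ in the other. A tame hop moves an isolated interstitial, so it preserves the cleanness of any large box.

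Let $W_e\ge0$ (entrywise) be the matrix of amplitudes of all other hops across $e$. Then

$$\pm W_e\le\zeta\Big(1+\sum_{e'\text{ near }e}h_{e'}\Big).\tag{9}$$

Indeed, if both configurations have an imperfect bond nearby, (3) bounds the amplitude by $CD^{-1/2}\sum h_{e'}$ in each. Otherwise one configuration has $h_{e'}\ge U/4$ nearby, and the amplitude is at most $C\sqrt D$. We then use $2\sqrt Dff'\le\sqrt{D/U}\,(f^2+Uf'^2)$.

### C. Number of interstitials

Let $Q$ be a box of side $\ell$, and let $rQ$ be the concentric box of side $r\ell$. For $F\subset Q$, let $N_F$ count the interstitials in $F$ if $5Q$ is clean, and let it vanish otherwise.

**Lemma 2.** *For disjoint boxes $Q_b$, $b\in S$, and squares $F_b\subset Q_b$ of side $\vartheta\ell$,*

$$\sum_{b\in S}N_{F_b}\le C\vartheta\,[\,T(H-E_0)+M|S|\,].\tag{10}$$

*Proof.* By splitting $S$ into boundedly many parts, we may assume that the boxes $5Q_b$ are well separated. Consider one box. Let $d(x)$ be the distance to the complement of $3Q$. Put $\chi_x=\frac12\min(1,d(x)/\ell)^2$ on $A$. On $B$, let $\chi$ be the maximum over the four neighbors. Write $\bar\chi=\sqrt{1-\chi^2}$.

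Define a quantum channel $\Phi$ that first measures whether $5Q$ is clean. If it is, $\Phi$ applies the Kraus operators

$$|X\rangle\mapsto\prod_{x\in Y}\chi_x\prod_{x\in X\setminus Y}\bar\chi_x\,|X\setminus Y\rangle\qquad(Y\subset X).$$

No term of $H$ touches two boxes, and no channel produces an energy below $E_0$. Thus $H-E_0\ge\sum_b(H-\Phi_b^*H)$.

The hops between clean and unclean states are not tame. By (9) and Lemma 1, they contribute at least $-\zeta(H-E_0+|S|)$.

For the remaining terms, single out one interstitial at $x$ and fix the rest $X'$ of the configuration. Put $g_x=f(X'\cup\{x\})/\sqrt{m(x)}$, with $g_x=0$ on forbidden sites. The quadratic form is the sum over $X'$ of

$$\frac14\sum_{\langle xy\rangle}\big[\chi_x^2g_x^2+\chi_y^2g_y^2-2(1-\bar\chi_x\bar\chi_y)g_xg_y\big]-\varepsilon\sum_x\chi_x^2m(x)g_x^2.\tag{11}$$

Take $x\in A$, $u=g_y-g_x$, and $v=(\bar\chi_x-\bar\chi_y)^2\le(\chi_y-\chi_x)^2$. The bracket equals

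$$\chi_y^2u^2+(\chi_y^2-\chi_x^2-v)g_xu-vg_x^2\ \ge\ \tfrac12\chi_y^2u^2-3(\chi_y-\chi_x)^2g_x^2.$$

Hence (11) is at least $\frac18\sum\chi_y^2(\nabla g)^2-C\sum\varpi mg^2$. Here $\varpi=(d+1)^2/\ell^4$ within distance 2 of $3Q$, and $\varpi=0$ elsewhere.

We now use a subdivision argument of the type in Ref. [13]. Partition $3Q$ into maximal dyadic squares of side $r\le\max(1,\alpha d/\sqrt M)$, with $d$ minimized over the square. Treat the other sites as unit squares.

The effective resistance between two points of a square of side $r\ge2$ is at most $C\ln r$. If the square contains a point of $X'$, then $g$ vanishes there, so $\sum g^2\le Cr^2M\sum(\nabla g)^2$ on the square. For small $\alpha$, half of the gradient term therefore exceeds $(C+1)\sum\varpi mg^2$ on such squares.

Interstitials that are alone in their squares cost at most $C\sum_{\rm squares}\max\varpi$. This is at most $CM/T$, because $\varpi/r^2\le CM/\ell^4$. Apart from this cost, (11) is at least

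$$c\Big[\sum_Q(\nabla g)^2+T^{-1}\sum_{Q\cap A}g^2\Big]\ge\frac c\ell\,\|g\|_{\ell^4(Q)}^2\ge\frac c{\vartheta T}\sum_Fg^2,$$

by the Sobolev and Cauchy-Schwarz inequalities. Summing over $X'$ and $b$ gives (10). ∎

### D. Structure factor

Lemma 1 gives $\langle h_e\rangle\le C$. Thus all bonds of $5Q$ are perfect with probability $1-\zeta$. Using (3) on the remaining event, and labeling the orientations by $\pm$, we obtain

$$T(\rho-k/2)=\langle N_Q^++N_Q^-\rangle+\zeta.\tag{12}$$

Lemma 2 now gives the upper bound in (6).

Let $Y$ count the imperfect bonds in a set $S$, let $S'$ be the bonds touching $S$, and put $F=e^{aY}$ with $a$ fixed. The ground-state equation gives

$$\langle F\psi|H-E_0|F\psi\rangle=\sum_{\{n,n'\}}|H_{nn'}|\,[F(n)-F(n')]^2\psi(n)\psi(n')\le C_at\sum_{e\in S'}\langle n_eF^2\rangle.$$

Apply Lemma 1 to $S'$, and use (3) and $t\le\sqrt D$. For large $D$, this gives $\langle F^2(Y-|S|/4)\rangle\le0$. Hence all bonds of $S$ are imperfect with probability at most $e^{-a|S|}$.

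If $\sigma_i\ne\sigma_j$, a dual loop of imperfect bonds surrounds $i$ or $j$, or winds around the torus. The Peierls sum therefore gives $\langle\sigma_i\sigma_j\rangle\ge1-\zeta$ for all $i,j$.

Write $n_i=k1_{n_i>0}+r_i$. Then $\langle r_i^2\rangle\le2(\rho-k/2)+\zeta$, and the staggered sum of the first term is $\frac k2\sum_i\sigma_i$. By the triangle inequality,

$$S(\pi,\pi)^{1/2}\ge k/2-C(M/T)^{1/2}-\zeta.$$

This proves (7).

## V. WORLD LINES IN A SPACE-TIME BLOCK

Here we show that a typical block contains of order $M$ world lines, and that the space between them is well connected.

### A. The free walk

The walk $X_s$ is a simple random walk run with an independent clock, which makes about $2s$ jumps in time $s$. The local limit theorem and reversibility give

$$P_x(X_s=y)\le Cm(y)/s\qquad\text{if }x\in A\text{ or }y\in A.\tag{13}$$

For $y\in A$, $|x-y|\le2\sqrt s$, and large $s$, we also have

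$$P_x\big(X_s=y,\ \textstyle\sup_{s'\le s}|X_{s'}-x|\le5\sqrt s\big)\ge c/s.\tag{14}$$

For a path $\gamma$ on a time interval, define $\mathrm{cap}(\gamma)=\sum_xm(x)P_x(X\text{ meets }\gamma)$. This is subadditive when the interval is split. Counting entrances into the neighborhood of $\gamma$ bounds it by $C(1+\text{duration}+\text{number of jumps})$.

If $\gamma$ is itself a walk of duration $u$, its mean capacity is at most $Cu/\ln u$. Indeed, with $X$ started from $m$, the mean coincidence time of the two walks up to time $2u$ is at most $2u$. After a meeting, it is at least $c\ln u$ by (14).

Divide time into *slots* of length $\sqrt\ell$. A path is *regular* if in each slot it makes at most $10\sqrt\ell$ jumps and has capacity at most $C_1\sqrt\ell/M$. Split a slot into intervals of length about $\ell^{1/4}$, and use Poisson tails and Azuma's inequality. For an absolute constant $C_1$, this gives

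$$P_x(\text{irregular in a given slot})\le e^{-\ell^{1/5}}.\tag{15}$$

### B. Blocks and open ends

Blocks are indexed by *nodes* $z=(a,j)\in\mathbb Z^2\times\mathbb Z$ with $|z|\le3n$, where $n=\lfloor L/(100R\ell)\rfloor$. Let $\Lambda_z(r)$ be the box of radius $rR\ell$ centered at $R\ell a$. Let $Q_z$ be the box of side $\ell$ with the same center. Put

$$\tau_z=10jT,\qquad I_z=\tau_z+[0,3T],\qquad J_z=\tau_z+[6T,7T].$$

A *link* is an ordered pair $(z,w)$ with $w=(a',j')$, $|a-a'|\le1$, and $j'\in\{j,j+1\}$. There are 18 links from each node.

A set of nodes is *sparse* if its mutual distances are at least 100. Events $E_z$ are *$\eta'$-rare* if $\mathbb P(\bigcap_{z\in S}E_z)\le\eta'^{|S|}$ for every sparse $S$. A union of $r$ such families is $r\eta'^{1/r}$-rare. We say *rare* when our choice of constants can make $\eta'$ as small as desired.

Tile space by boxes $Q$ of side $\ell$. An open end in $Q$ is clean if $5Q$ is clean just before and after it.

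**Lemma 3.** *Let $S$ be sparse. For each $z\in S$, choose at most eight intervals $I\subset\tau_z+[-100T,100T]$ of length at least $T/\sqrt M$. Consider trajectories with one clean open end in $(A\cap\Lambda_z(20))\times I$ for each chosen $I$. Their weight, summed over the sites and integrated over the times of the ends, is at most*

$$C^{|S|}\prod_I\big(R^2\ell\sqrt M\,|I|\big).$$

*Proof.* Let $\mathcal A_Q$ be $\sum_{x\in A\cap Q}(a_x+a_x^\dagger)$, restricted to clean transitions. Cauchy-Schwarz gives $\mathcal A_Q\le\ell\sqrt M(1+N_Q/M)$. Put

$$W(\tau)=\sum_{z,I}\frac{1_I(\tau)}{R^2\ell\sqrt M|I|}\sum_{Q\cap\Lambda_z(20)\ne\emptyset}\mathcal A_Q.$$

By Lemma 2, $W\le CM^{-1/2}(H-E_0)+q$ with $\int q\le C|S|$. The required weight occurs in the expansion of (5), up to a factor $(8!)^{|S|}$. ∎

We use the lemma by deleting pieces of world lines. By (4), each deleted piece contributes $CR^4MT^3$ times its maximal weight for fixed ends.

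### C. Typical blocks

A *candidate* for the link $(z,w)$ is a triple $(x,s,s')$ with $x\in A\cap Q_z$, $s\in I_z$, $s'\in J_w$, and $n_x=k+1$ at time $s$. We measure candidates by $\sum_x\int ds\,ds'$. The corresponding *piece* is the world line from its *tail* $(x,s)$ to its *head* at time $s'$. We say that the tail is at $z$ and the head is at $w$.

Regard some stretches of world lines as obstacles. A tail at $z$ is *free* if, with probability at least $\kappa$, a walk from it stays in $\Lambda_z(2)$, meets no obstacle until $\tau_z+4T$, and is then on $A$. A head at $w$ is free if the same holds in $\Lambda_w(2)$, backward to time $\tau_w+5T$.

A candidate is *usable* if its piece stays in $\Lambda_z(1)$, ends on $A$, and has both ends free relative to all other world lines.

Divide space into cells of side $\theta\ell$ and time into windows of length $\theta^2T$, with $\theta$ small and dyadic. For a cell $F$, let $F^+$ be the concentric square of side $20\theta\ell$. Consider the following properties of $z$. Properties (G2) and (G4) refer to times in $\tau_z+[-20T,20T]$.

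- **(G1)** During $\tau_z+[-30T,30T]$, the box $\Lambda_z(10)$ is clean, and it contains an imperfect bond for total time at most 1.
- **(G2)** Every one-slot stretch of a world line that visits $\Lambda_z(9)$ is regular.
- **(G3)** $\int_{I_z}N_{Q_z}\,d\tau\ge c_0MT$.
- **(G4)** $\int N_{F^+}\,d\tau\le C_2\theta^3MT$ for every window and every cell in $\Lambda_z(8)$.
- **(G5)** Each link from $z$ has usable candidates of measure at least $c_0MT^2/2$.

Neighboring nodes that satisfy (G1) have the same orientation, since at some time both boxes are perfect.

**Lemma 4.** *It is rare that neither orientation satisfies (G1)–(G5).*

*Proof.* We treat each property assuming the preceding ones.

*(G1).* During the time interval of each $z\in S$, let $W$ contain $a\sum W_e$, summed over the bonds touching $\Lambda_z(10)$. Add $a$ times the indicator of an imperfect bond in that box. By (9) and Lemma 1, (5) holds with $\int q\le\zeta|S|$ for any fixed $a$.

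A failure requires a hop that is not tame, or imperfect bonds for a time longer than 1. Either contributes a factor at least $1+a$ to (5). Since $a$ is arbitrary, failure is rare.

*(G2).* A failure is witnessed by a short stretch of a world line. This is either a burst of jumps, from a jump out of $A$ to a jump into $A$, or one slot prolonged until the path is on $A$. By (4), (15), and the Poisson tail, the possible witnesses near $z$ have total weight at most $\ell^Ce^{-\ell^{1/5}}$. Delete one witness for each $z\in S$. For fixed open ends, the remaining trajectories have weight at most 1, since $\|a_x\|=1$.

*(G3).* Suppose it fails, and put $\nu=\lceil2c_0M\rceil$. Then $N_{Q_z}\le\nu$ for at least half of the times $s$ in the first third of $I_z$, and half of the times $s'$ in the last third.

Between two such times, insert $\nu$ regular paths that begin and end on $A$ and stay in $\frac12Q_z$. The available paths have $\sum_xP_x$-measure at least $c_1T$, with $c_1$ absolute. Those that meet an existing or previously inserted path have measure at most

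$$\frac{C_1}M\int_{I_z}N_{Q_z}\,d\tau+\frac{3C_1\nu T}M\le10C_1c_0T.$$

Choose $c_0$ to make this at most $c_1T/2$. Insertion then multiplies the weight by at least $(e^{K_0}c_1T/2)^\nu/\nu!$. The original trajectory can be recovered by following the inserted world lines.

The operator that adds a set of $\nu$ interstitials to a state with $N_{Q_z}\le\nu$ has squared norm at most $\binom T\nu\binom{2\nu}\nu\le(4T)^\nu/\nu!$, by the Schur test. Take $e^{K_0}c_1\ge16$, insert at all $z\in S$, and average over the times. The failure probability is at most $(4\cdot2^{-\nu})^{|S|}$.

*(G4).* Choose one cell and one window for each $z\in S$. Apply (5) and (10) with $W=\sum N_{F^+}/(C\theta T)$ during these windows. For $C_2=2C$, the probability of failure at all of them is at most $e^{-\theta^2M|S|}$. There are at most $CR^2\theta^{-4}$ choices per node.

*(G5).* By (G1) and (G3), the candidates have measure at least $(c_0M-1)T^2$. Those whose pieces stay in $\Lambda_z(1)$ and end on $B$ form a fraction at most $1/T$.

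Consider world lines that leave $\Lambda_z(1)$ before $\tau_z+17T$. Stop each when it first reaches distance $r$ from the center, adding one jump if needed to end on $A$. Average over integers $r\in[R\ell/2,R\ell]$. By (G2), the stopped path has $j\le CT$ jumps.

By the hitting-time theorem, a simple random walk first reaches a line at distance $d$, at step $j$ and at a given site, with probability $d/j$ times the unrestricted probability. For $d\ge R\ell/3$, this is at most

$$Cdj^{-2}e^{-cd^2/j}\le C\ell^{-3}e^{-cR^2}.$$

The jump times have total density at most 2, and each final site arises from boundedly many $r$. The averaged weight for fixed ends is therefore at most $Ce^{-cR^2}/T^2$. Lemma 3, with a factor $T$ for the choice of $s'$, bounds the expected product of the escaping measures by $(CR^4e^{-cR^2}MT^2)^{|S|}$.

Next, delete a piece that stays in $\Lambda_z(1)$ but has an end that is not free. Given the rest of the trajectory, (13) bounds its weight for fixed ends by $C(\kappa+\zeta)/T$. The corresponding product is at most $(CR^4\kappa MT^2)^{|S|}$.

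Choose $R$ large and then $\kappa$ small, and apply Markov's inequality. ∎

Property (G3), stationarity, and (12) give the lower bound in (6).

### D. Connecting free ends

**Lemma 5.** *There are $\theta,\kappa'>0$ with the following property. Let $z$ satisfy (G1), (G2), and (G4), and let $(z,w)$ and $(z',w)$ be links. Take any part of the world lines as obstacles. For a free tail at $z'$ and a free head at $w$, the connecting paths in $\Lambda_{z'}(4)$ that meet no obstacle have $\Omega$-weight at least $2\kappa'/T$.*

*Proof.* By (13), the walk from the tail reaches at least $c\kappa T$ sites of $A$ at time $\tau_{z'}+4T$, each with probability at least $c\kappa/(R^2T)$. Put $u=\theta^2T$. Some cell contains at least $\alpha u$ of these sites, where $\alpha=c\kappa/R^2\le1/4$. The same holds for the head at time $\tau_w+5T$.

Consider one window and two equal or adjacent cells $F,F'$. By (14), each pair of their $A$ sites is joined by paths well inside $F^+$ with weight at least $c/u$. By (G2) and (G4), the obstacles remove a total weight of at most

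$$(C_1/M)\int N_{F^+}\,d\tau\le C\theta u.$$

Thus all but $C\theta u^2$ pairs retain weight $c/(2u)$.

From any $\alpha u$ sites of $A\cap F$, all but $C\theta u/\alpha$ sites of $A\cap F'$ therefore receive total weight at least $c\alpha/4$. Choose $\theta$ so that $C\theta/\alpha\le\alpha/2$. The receiving set then has at least $\alpha u$ sites, so the step can be repeated.

There are $\theta^{-2}$ or $11\theta^{-2}$ windows. For small $\theta$, this exceeds the $CR/\theta$ steps needed to reach the cell selected for the head. The last receiving set contains at least $\alpha u/2$ of the sites selected there. Multiplying the three weights gives a positive constant times $T^{-1}\cdot T\cdot T^{-1}$. ∎

## VI. BOSE-EINSTEIN CONDENSATION

We now cut out a few pieces per block and reconnect their ends. Moving one unmatched end along a random route will give (8).

### A. Reconnection of world lines

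For each link, mark candidates by an independent Poisson process of intensity $p/T^2$, where $p=p_0/M$. A mark sits at the tail and records $(z,w,s')$. The two orientations are marked independently.

A marked piece is *admissible* if:

- $\Lambda_z(5)$ is clean throughout its duration;
- it stays in $\Lambda_z(4)$ and ends in $A\cap\Lambda_w(2)$;
- it carries no other mark.

Admissible pieces are disjoint. Adding or deleting them does not affect the cleanness of any box.

Take a tail $u$ at $z$ and a head $v$ at $w$, where $(z,w)$ is a link and $\Lambda_z(5)$ is clean between their times. Let $K(u,v)$ be the $\Omega$-weight of connecting paths in $\Lambda_z(4)$ that meet no obstacle. Include for each path its probability $e^{-O(p)}\ge1/2$ of carrying no further mark. In all other cases put $K=0$. By (13), $K\le C/T$. Call the pair *strong* if $K\ge\kappa'/T$.

A set of admissible pieces is *removable* if the ends of each form a strong pair once the whole set is deleted. Deleting obstacles increases $K$, so unions of removable sets are removable. Delete the largest one. The *bath* is the remaining marked trajectory, with its open ends labeled by their nodes.

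Join any of these ends in strong pairs, using marked paths that meet neither the bath nor one another. The new pieces are exactly the largest removable set of the resulting trajectory. Indeed, any further removable pieces would lie in the bath and would have been removable before. Thus the bath is recovered uniquely from every complete or partial reconnection.

For each strong pair that is not actually joined, independently sample a *ghost* path from the normalized measure defining $K$. Let $\mathcal G$ record the bath and all these paths, real and ghost, without recording which are real. Two pairs with four distinct ends *conflict* if their paths meet.

By (4), given $\mathcal G$, the real pairs form a random perfect matching without conflicts, with weight $pK(u,v)/T^2$ per pair. Let $Z$ be its partition function. Let $Z_{uv}$ be the same sum with $u$ and $v$ left unmatched.

Write $G(x,s;y,s')=\langle\mathcal Ta_y^\dagger(s')a_x(s)\rangle$. Since the bath is recoverable, and marks and ghosts have total probability one,

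$$\mathbb E\sum_{u\text{ at }z,\ v\text{ at }w}\frac{Z_{uv}}Z\le\sum_{x\in Q_z}\sum_{y\in\Lambda_w(2)}\int_{I_z}\!ds\int_{J_w}\!ds'\,G(x,s;y,s')\tag{16}$$

for any nodes $z,w$, however far apart.

### B. Open nodes

An end is *live* if it is free relative to the bath, forms a strong pair with every free end linked to it, and belongs to no conflicting pair. This depends only on $\mathcal G$. Live ends can be rematched along links without any constraint.

*Retain* each real pair of live ends independently, with probability $\kappa'/(TK)\in[c\kappa',1]$. Let $\nu_{zw}$ count the retained pairs on the link $(z,w)$. A node is *open* if, for one orientation, it satisfies (G1) and has $\nu_{zw}\ge n_0$ on all its links. Otherwise it is *closed*.

**Lemma 6.** *For any $\eta>0$ and $n_0$, the remaining constants can be chosen so that every set $S$ of nodes is entirely closed with probability at most $\eta^{|S|}$.*

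*Proof.* We first show that conflicts involving a tail at $z$, or a head at a node linked from $z$, are rare. Such a conflict involves the ends of $r\le4$ real pieces, all in $\Lambda_z(20)$. The law of each ghost is at most $(T/\kappa')\Omega$.

Sum over the $r$ marks using the Mecke formula, which gives the factor $(p/T^2)^r$, and delete the $r$ pieces. For fixed ends, the integral over real and ghost paths is at most $CT^{-r}$.

Put $h=M^{-1/4}$. Suppose the four end times of the conflicting paths differ pairwise by at least $hT$. Any meeting time is then at least $hT/2$ from both ends of one path. By (13), the weight of that path, given the other path $\gamma$, is at most $(C/hT)^2\mathrm{cap}(\gamma)$.

Regular paths have capacity at most $CT/M$, and irregular ones are negligible by (15). The bound $CT^{-r}$ therefore improves by a factor $CM^{-1/2}$.

The other arrangements of times are covered by $O(1/h)$ choices of two intervals of length $2hT$. In Lemma 3, they gain a factor $Ch$. Since

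$$(p/T^2)^r\,T^{-r}\,(R^4MT^3)^r=(R^4p_0)^r,$$

the expected product of the numbers of conflicts over a sparse $S$ is at most $(CM^{-1/4})^{|S|}$.

Now let $z$ satisfy (G1)–(G5). On each link, fix usable candidates of measure exactly $c_0MT^2/2$. They receive a Poisson number of marks with mean $c_0p_0/2$. The probability that one of these pieces carries another mark is at most $Cp_0p$.

Otherwise the pieces are admissible, and Lemma 5 shows that they are removable. Their ends remain free relative to the bath. By Lemma 5 again, these ends are live unless there is a conflict. For large $p_0$, at least $n_0$ pieces are retained on each link with probability close to one.

The marking and retention steps are conditionally independent on sparse sets. With Lemma 4, this shows that closed nodes are rare. Every set of nodes has a sparse subset containing a fixed fraction of it, which completes the proof. ∎

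### C. Random routes

Fix nodes $o=(0,0)$ and $o'=(a,n)$ with $|a|\le n/2$. We use a version of the unpredictable paths of Ref. [10].

Let $\Delta_{r,i}(j)=(1-|2^{-r}j-i|)_+$ for integers $r\ge0$ and $i$, keeping only the functions supported in $[0,n]$. With independent $\xi_{r,i}$ uniform on $[-1,1]^2$, put

$$\gamma(j)=\Big\lfloor ja/n+c_*\sum_{r,i}2^{3r/4}\xi_{r,i}\Delta_{r,i}(j)\Big\rfloor.$$

For a small absolute $c_*$, consecutive values differ by at most 1. The points $(\gamma(j),j)$ form a *skeleton* from $o$ to $o'$.

For two independent skeletons, let $f_j=e^{-|\gamma(j)-\gamma'(j)|/4}$. Take $j_1<\dots<j_l$, put $j_0=0$, and let $d_i=1+\min(j_i-j_{i-1},n-j_i)$. Whenever $d_i$ is large, some $\Delta$ of width comparable to $d_i$ is at least $1/2$ at $j_i$ and vanishes at all earlier $j$'s in the list.

Integrating the corresponding coefficients from last to first gives $\mathbb E\prod_if_{j_i}\le\prod_iCd_i^{-3/2}$. The sum over $j_1,\dots,j_l$ is at most $C^l$. Hence, for a small absolute $\alpha_*$,

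$$\mathbb E\exp\Big(\alpha_*\sum_jf_j\Big)\le2.\tag{17}$$

Group closed nodes into *clusters* using steps of length at most 2. Let $\mathcal E$ be the event that no cluster contains or surrounds $o$ or $o'$, and none has more than $n/10$ nodes. For small $\eta$ and large $n$, Lemma 6 gives $\mathbb P(\mathcal E)\ge9/10$.

We need Kesten's boundary theorem [15]. Suppose a finite set in $\mathbb Z^3$ is connected by steps of length 1 in the maximum norm. Then the sites at distance 1 from it that are joined to infinity by nearest-neighbor paths outside it form a nearest-neighbor connected set.

On $\mathcal E$, complete the skeleton to a nearest-neighbor path. Detour along these boundaries around the closed components that it hits, and erase loops. This gives a *route* of open nodes, all with the orientation of $o$.

Two routes share at most $C\sum_jf_j+27\sum|\mathcal C|$ nodes. The last sum runs over clusters within distance 2 of both skeletons. Such a cluster near $(\gamma(j),j)$ satisfies $e^{-|\mathcal C|}\le Cf_j$. For large $n_0$, summing over disjoint families of possible clusters gives

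$$\mathbb E\exp\Big(\frac{54}{n_0}\sum|\mathcal C|\Big)\le\exp\Big(\sum_{\mathcal C}(2\eta)^{|\mathcal C|}\Big)\le\exp\Big(C\eta\sum_jf_j\Big).$$

Let $\Theta$ be the average of $\exp[2(\text{number of shared nodes})/n_0]$ over two independent skeletons. By (17), we can fix $\eta$ and $n_0$ so that $\mathbb E[1_{\mathcal E}\Theta]\le2$. For one of the two orientations, which we now fix,

$$\mathbb P(\mathcal E,\ \Theta\le10,\ o\text{ has this orientation})\ge1/4.\tag{18}$$

### D. Lower bound on the condensate

*Select* each retained pair by an independent fair coin. The number $Y_{zw}$ selected on a link is binomial with parameters $\nu_{zw}$ and $1/2$. Let $O_z=\sum_wY_{zw}$ and $O'_w=\sum_zY_{zw}$ count the selected tails and heads.

Let $\Pi(O,O')$ be the number of perfect matchings along links with these numbers of ends, divided by $\prod_zO_z!$. Define

$$r(Y)=\frac{\Pi(O+1_o-1_{o'},O')}{\Pi(O,O')}$$

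if $O_{o'}\ge1$ and some retained pair with tail at $o$ is unselected. Otherwise put $r=0$. Define $r'$ by exchanging $o$ and $o'$.

*Lower bound on $r+r'$.* Condition on everything except the coins, on the event in (18). For each step $z\to z'$ of a route, choose a node $w$ linked from both. Add $+1$ to the link $(z,w)$ and $-1$ to $(z',w)$. This defines $g_{zw}\in\{0,\pm1\}$. Adding $g$ to $Y$ changes $O$ by $1_o-1_{o'}$ and leaves $O'$ unchanged.

Define a new expectation $\mathbb E'$ by choosing a random route and forcing one coin on each link with $g\ne0$. The coin is set to 0 if $g=1$, and to 1 if $g=-1$. Relative to fair coins, the laws of $Y$ and $Y+g$ have densities equal to the route averages of

$$\prod_{(z,w)}\big[1\mp g_{zw}(2Y_{zw}/\nu_{zw}-1)\big].$$

The variables $2Y_{zw}/\nu_{zw}-1$ on these links are independent and centered, with variance at most $1/n_0$. Two routes share at most twice as many links as nodes. Both densities therefore have second moment at most $\Theta$.

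By construction, $r(Y)\,r'(Y+g)=1$. Two applications of Cauchy-Schwarz give

$$1\le\mathbb E'\sqrt{r(Y)}\ \mathbb E'\sqrt{r'(Y+g)}\le\Theta\sqrt{\mathbb E_{\rm coins}r\ \mathbb E_{\rm coins}r'}.$$

With (18), we conclude that

$$\mathbb E(r+r')\ge1/20.\tag{19}$$

*Upper bound on $r$.* Given $\mathcal G$, split the weight of each linked pair of live ends into $\omega=p\kappa'/(2T^3)$ and a positive remainder. Selecting a pair is exactly choosing the first summand. Hence

$$Z=\sum_{\mathcal M}\mathrm{wt}(\mathcal M)\,\omega^{|O|}\,\Pi(O,O')\prod_zO_z!,$$

where $\mathcal M$ is the set of unselected pairs and all ends outside it are live. Each $Z_{uv}$ has the same expansion.

Take a term with $r\ne0$, and choose a live pair $(u_0,v)\in\mathcal M$ with $u_0$ at $o$. Multiplying the term by $r$ replaces a selected tail $u$ at $o'$ by $u_0$ in the count of matchings, with an extra factor $O_{o'}/(O_o+1)$. The numerator accounts for the choice of $u$.

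Removing the weight of $(u_0,v)$, which is at most $Cp/T^3$, leaves a term of $Z_{uv}$. Each such term arises at most $O_o+1$ times, once for each possible $u_0$. Therefore

$$\mathbb Er\le\frac{Cp}{T^3}\sum_{w:\,(o,w)\text{ a link}}\mathbb E\sum_{u\text{ at }o',\ v\text{ at }w}\frac{Z_{uv}}Z.\tag{20}$$

The same bound holds for $r'$ with $o$ and $o'$ exchanged.

*Conclusion.* The vector $\psi$ is nonnegative, $a_x\le b_x$ entrywise, and $\|e^{-\tau(H-E_0)}\|\le1$. By translation invariance, the sum of $G$ over either site is at most

$$L^{-2}\max\Big(\big\|\textstyle\sum_xb_x\psi\big\|^2,\ \big\|\sum_xb_x^\dagger\psi\big\|^2\Big)=L^2\rho_0+1,$$

for either order of the two times.

Combine (16), (19), and (20), and sum over the at least $n^2$ choices of $o'$. Each site lies in boundedly many of the boxes near these nodes. The two time integrals contribute $CT^2$, and the sum over sites near $o$ contributes $CT$. Thus

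$$n^2\le Cp\,(L^2\rho_0+1).$$

Since $n^2\ge cL^2/T$ and $p=p_0/M$, we obtain $\rho_0\ge cM/T$ for large $L$. Together with (6), this proves (8) and completes the proof of the theorem. ∎

## VII. SUMMARY

We have proved that the two-dimensional extended Bose-Hubbard model has supersolid ground states just above each filling $k/2$, when $4V$ slightly exceeds $U$ and the hopping is small. The condensate density is at least a fixed multiple of the doping. All reconnections in the proof occur inside one crystal domain, so the coexistence does not come from separate solid and superfluid regions.

The theorem establishes the interstitial supersolid of Refs. [4,6] in the thermodynamic limit, for arbitrarily small hopping and beyond the third lobe. It does not cover the supersolid at and below half-filling, which Ref. [6] finds at large hopping and for which the evidence remains numerical. We have not computed the threshold $\delta$, and we have bounded the condensate density rather than the winding-number stiffness.

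## References

[1] A. F. Andreev and I. M. Lifshitz, Sov. Phys. JETP **29**, 1107 (1969).

[2] G. V. Chester, Phys. Rev. A **2**, 256 (1970).

[3] G. G. Batrouni and R. T. Scalettar, Phys. Rev. Lett. **84**, 1599 (2000).

[4] P. Sengupta, L. P. Pryadko, F. Alet, M. Troyer, and G. Schmid, Phys. Rev. Lett. **94**, 207202 (2005).

[5] M. Iskin, Phys. Rev. A **83**, 051606(R) (2011); T. Kimura, Phys. Rev. A **84**, 063630 (2011).

[6] T. Ohgoe, T. Suzuki, and N. Kawashima, *Ground-State Phase Diagram of the Two-Dimensional Extended Bose-Hubbard Model*, arXiv:1206.3670 (2012).

[7] C. Borgs, R. Kotecký, and D. Ueltschi, Commun. Math. Phys. **181**, 409 (1996).

[8] T. Kennedy, E. H. Lieb, and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988); M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

[9] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint, github.com/openai/math (2026).

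[10] I. Benjamini, R. Pemantle, and Y. Peres, Ann. Probab. **26**, 1198 (1998); O. Häggström and E. Mossel, Ann. Probab. **26**, 1212 (1998).

[11] E. Abbe, L. Massoulié, A. Montanari, A. Sly, and N. Srivastava, *Group Synchronization on Grids*, arXiv:1706.08561 (2017).

[12] C. Garban and T. Spencer, *Continuous symmetry breaking along the Nishimori line*, arXiv:2109.01617 (2021).

[13] E. H. Lieb and J. Yngvason, J. Stat. Phys. **103**, 509 (2001).

[14] R. L. Dobrushin, Funct. Anal. Appl. **2**, 302 (1968).

[15] H. Kesten, in *Lecture Notes in Mathematics* **1180** (Springer, 1986), p. 125; Á. Timár, *Boundary-connectivity via graph theory*, arXiv:0711.1713.
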